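\documentclass{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage{hyperref}

\title[Cobham's theorem for multivariate Mahler functions]{Cobham's theorem for multivariate Mahler functions attached to different monomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nt}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\z}{\bm{z}}
\newcommand{\f}{\bm{f}}
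\newcommand{\ph}{\bm{\varphi}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\tr}{\operatorname{tr.deg}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\begin{abstract}
We determine exactly which pairs of monomial maps satisfy Cobham's theorem for Mahler functions of several variables. Let $S$ and $T$ be non-singular matrices of nonnegative integers with no periodic variable. In characteristic zero, some non-rational power series is a Mahler function for both maps if and only if a power of $S$ and a power of $T$ have a common nonnegative eigenvector with the same eigenvalue. When this happens for no pair in a finite family of maps, the corresponding fields of Mahler functions are linearly disjoint over the rational functions. The matrices need not commute, they may be reducible, and their spectral radii may be equal. In positive characteristic we obtain algebraic disjointness.
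\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

When power series satisfy functional equations for unrelated operators, one expects that there is no algebraic relation between them, unless some of them are rational. The first difficulty is to decide which operators are unrelated. We settle this question for linear Mahler equations in any number of variables.

Let $k$ be a field, let $\z=(z_1,\ldots,z_n)$, and put $K=k(\z)$ and $\Omega=\Frac k[[\z]]$. A non-singular $n\times n$ matrix $T$ with nonnegative integer entries defines an endomorphism $\sigma_T$ of $k[[\z]]$, and hence of $\Omega$, by
$$\sigma_T\Big(\sum_{u\in\N^n}a_u\z^u\Big)=\sum_{u\in\N^n}a_u\z^{Tu}\,.$$
A series $f\in k[[\z]]$ is an \emph{$M_T$-function} if
$$p_0f+p_1\sigma_T(f)+\cdots+p_m\sigma_T^m(f)=0$$
for some polynomials $p_0,\ldots,p_m\in k[\z]$, not all zero. We write $\MM_T\subseteq\Omega$ for the field generated over $K$ by all $M_T$-functions.

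If a power of $\sigma_T$ fixes a variable, then every series in that variable is an $M_T$-function. We exclude only this degenerate situation. Following Brechler \cite{Bre}, we say that a non-singular matrix $T$ is in the \emph{class $\F$} if no variable is fixed by a positive power of $\sigma_T$.

In 1969, Cobham \cite{Cob} proved that a sequence which is automatic in two multiplicatively independent bases is ultimately periodic. Semenov \cite{Sem} extended this result to subsets of $\N^n$. In the 1980s, Loxton and van der Poorten conjectured a functional version (see \cite{vdP}): a power series in one variable which satisfies Mahler equations in two multiplicatively independent bases is rational. In characteristic zero this was proved by Adamczewski and Bell \cite{AB}, and then by Sch\"afke and Singer \cite{SS}. Adamczewski, Dreyfus, Hardouin and Wibmer \cite{ADHW} strengthened it to the algebraic independence of two non-rational functions, and Adamczewski and Faverjon \cite{AF2} treated any number of bases. See also \cite{AF3} for linear disjointness in connection with values.

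In several variables, the closest results that we know of are the theorems of \cite{AF2} on values of Mahler functions. For series with algebraic coefficients they give functional statements by specialization. They require matrices under which all variables tend to zero at the same speed, and which have no root of unity as an eigenvalue. Different matrices are separated there by the multiplicative independence of their spectral radii, although some other pairs can be reached through a block diagonal matrix.

In general, the spectral radii do not decide the question. The matrices $\Diag(2,3)$ and $\Diag(2,5)$ have multiplicatively independent spectral radii, but they share the Mahler function $\sum_j z_1^{2^j}$. In the other direction, all eigenvalues of
$$\begin{pmatrix}2&1\\0&2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}2&0\\1&2\end{pmatrix}$$
are equal, but we will see that their fields of Mahler functions are linearly disjoint in characteristic zero. The relevant condition is the following.

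\begin{defi}\label{defi:res}
Two matrices $S$ and $T$ in the class $\F$ are \emph{resonant} if there are integers $a,b\geq1$, a non-zero vector $p\in\R_{\geq0}^n$ and a real number $\lambda$ such that $S^ap=T^bp=\lambda p$.
\end{defi}

For $n=1$, resonance is multiplicative dependence. Our main result is the following.

\begin{theo}[Cobham's theorem for monomial maps]\label{thm:main}
Assume that $k$ has characteristic zero, and let $T_1,\ldots,T_r$ be in the class $\F$. The following are equivalent.
\begin{enumerate}
\item The matrices $T_1,\ldots,T_r$ are pairwise non-resonant.
\item For $i\neq j$, every series which is both an $M_{T_i}$-function and an $M_{T_j}$-function is rational.
\item The fields $\MM_{T_1},\ldots,\MM_{T_r}$ are linearly disjoint over $K$.
\end{enumerate}
\end{theo}

Condition (3) says that the algebraic relations over $K$ between these Mahler functions are generated by the relations which involve a single matrix $T_i$. In particular, we obtain an algebraic independence criterion.

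\begin{coro}\label{coro:indep}
Assume that $k$ has characteristic zero. Let $T_1,\ldots,T_r$ be pairwise non-resonant matrices in the class $\F$, and let $f_i$ be a non-rational $M_{T_i}$-function for each $i$. Then $f_1,\ldots,f_r$ are algebraically independent over $K$.
\end{coro}

For the two most common kinds of matrices, the criterion takes a simple form.

\begin{coro}\label{coro:special}
Assume that $k$ has characteristic zero, and let $S,T$ be in the class $\F$.
\begin{enumerate}
\item If $S$ and $T$ are primitive, they share a non-rational Mahler function if and only if their Perron--Frobenius eigenvectors are proportional and their spectral radii are multiplicatively dependent.
\item If $S=\Diag(s_1,\ldots,s_n)$ and $T=\Diag(t_1,\ldots,t_n)$, they share a non-rational Mahler function if and only if $s_m$ and $t_m$ are multiplicatively dependent for some $m$.
\end{enumerate}
\end{coro}

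Most of the paper is spent on the next statement, which holds in every characteristic. Recall that extensions $E_1,\ldots,E_r$ of a field $E$, contained in a common field, are \emph{algebraically disjoint} over $E$ if
$$\tr_E(\bm\xi_1,\ldots,\bm\xi_r)=\tr_E(\bm\xi_1)+\cdots+\tr_E(\bm\xi_r)$$
for all finite families $\bm\xi_i$ in $E_i$.

\begin{theo}[Algebraic disjointness]\label{thm:free}
Let $k$ be any field, and let $T_1,\ldots,T_r$ be pairwise non-resonant matrices in the class $\F$. Then $\MM_{T_1},\ldots,\MM_{T_r}$ are algebraically disjoint over $K$.
\end{theo}

There are two obstacles. Since the operators need not commute, two equations do not give a consistent system as in \cite{SS}. Since the variables may grow at different speeds, Mahler's method does not apply directly. We split each Mahler function into pieces, one for each speed, and we iterate each piece its own number of times so that all pieces reach the same scale. In the limit, the pieces become series supported on pairwise transverse monoids, and we show that such series are independent.

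To pass from Theorem \ref{thm:free} to Theorem \ref{thm:main}, we need $\MM_T$ to be a regular extension of $K$. For $k=\overline{\Q}$, this was proved by Brechler \cite[Proposition 4.3]{Bre} as a consequence of his rational-transcendental dichotomy. Proposition \ref{prop:regular} below covers every field of characteristic zero. Regularity can fail in positive characteristic, and we do not prove linear disjointness there.

\section{Basic properties of monomial maps and Mahler systems}

\subsection{Mahler vectors}

In this subsection, we fix the notation and replace equations by systems.

\begin{nt}
We let $\N=\{0,1,2,\ldots\}$, and $e_1,\ldots,e_n$ is the canonical basis of $\R^n$. For a vector $u$ with nonnegative coordinates, $|u|$ is the sum of its coordinates. For a non-zero power series $f$, $\ord f$ is the least total degree of a monomial of $f$. This extends to a valuation on $\Omega$. We write $\sigma$ for $\sigma_T$ when the matrix is clear.

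A \emph{$T$-Mahler vector} is a column $\f\in k[[\z]]^m$ such that $\f=A\,\sigma(\f)$ for some $A\in\GL_m(K)$.
\end{nt}

The following facts are standard. For $k=\overline\Q$, see \cite[Section 2]{Bre}.

\begin{lem}\label{lem:basic}
Let $T$ be in the class $\F$.
\begin{enumerate}
\item The map $\sigma$ sends $K$-linearly independent families in $\Omega$ to $K$-linearly independent families.
\item For $e\geq1$, the $M_{T^e}$-functions are exactly the $M_T$-functions.
\item The coordinates of a $T$-Mahler vector are $M_T$-functions. Every finite subset of $\MM_T$ lies in $K(\f)$ for some $T$-Mahler vector $\f$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we may assume that the family $(f_i)$ consists of power series. Suppose that $\sum_ip_i\sigma(f_i)=0$ with $p_i\in k[\z]$. Write $p_i=\sum_\gamma\z^\gamma\sigma(p_{i,\gamma})$, where $\gamma$ runs through representatives of $\Z^n/T\Z^n$ and the $p_{i,\gamma}$ are Laurent polynomials. The series $\z^\gamma\sigma(\sum_ip_{i,\gamma}f_i)$ have disjoint supports and sum to zero. Hence each of them vanishes, and all the $p_{i,\gamma}$ are zero.

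A series $f$ is an $M_T$-function if and only if the $K$-span $V_f$ of the $\sigma^j(f)$, $j\in\N$, has finite dimension. This gives (2) and the first part of (3). Finally, a finite sum of such spaces $V_f$ is stable under $\sigma$ and has a basis $\f$ made of power series. By (1), $\sigma(\f)$ is another basis, so $\f$ is a $T$-Mahler vector.
\end{proof}

\subsection{The levels of a matrix}

We now sort the variables according to their growth under iteration.

\begin{prop}\label{prop:levels}
Let $T$ be in the class $\F$. After replacing $T$ by a power, there are a partition of $\{1,\ldots,n\}$ into non-empty sets $I_1,\ldots,I_t$, pairs $(\lambda_\tau,c_\tau)\in\R_{>1}\times\N$ which increase strictly with $\tau$ in the lexicographic order, and non-zero vectors $p_1,\ldots,p_n\in\R^n_{\geq0}$, with the following properties for every $\tau$.
\begin{enumerate}
\item If $m\in I_\tau$, then $j^{-c_\tau}\lambda_\tau^{-j}\,T^je_m\to p_m$ as $j\to\infty$, and $Tp_m=\lambda_\tau p_m$.
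\item The span of the $e_m$ with $m\in I_1\cup\cdots\cup I_\tau$ is stable under $T$.
\item The diagonal block $D_\tau$ of $T$ indexed by $I_\tau$ is non-singular, and $|D_\tau u|\geq2|u|$ for all $u\in\N^{I_\tau}$.
\end{enumerate}
\end{prop}

We say that the variables $z_m$ with $m\in I_\tau$ have \emph{level} $\tau$.

\begin{proof}
By Perron--Frobenius theory, we may replace $T$ by a power which, up to a permutation of the indices, is block triangular with primitive diagonal blocks. No diagonal block is zero, since $T$ is non-singular.

Fix $m$, and let $W$ be the span of the basis vectors which occur in some $T^le_m$ with $l\in\N$. It is stable under $T$. Let $\lambda$ be the spectral radius of $T|_W$. As the blocks are primitive, $\lambda$ is the only eigenvalue of $T|_W$ of modulus $\lambda$. Each basis vector of $W$ is bounded coordinatewise by some $T^le_m$, so
$$\lambda^j\leq\|T^j|_W\|\ll|T^je_m|\,.$$
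Thus $e_m$ has a non-zero component in the generalized eigenspace of $\lambda$. By the Jordan decomposition, there is $c\in\N$ such that $j^{-c}\lambda^{-j}T^je_m$ tends to a non-zero eigenvector $p_m$ for $\lambda$. This vector is nonnegative. A matrix in the class $\F$ satisfies $|T^nu|\geq2|u|$ for all $u\in\N^n$ (see \cite[Section 2.4]{Bre}), so $\lambda>1$.

Grouping the indices according to the pair $(\lambda,c)$ gives (1). If $e_{m'}$ occurs in $Te_m$, then $|T^je_{m'}|\leq|T^{j+1}e_m|$, which gives (2).

By (2), the restriction of $T$ to the levels at most $\tau$ has the form
\begin{equation}\label{eq:block}
\begin{pmatrix}T'&C\\0&D_\tau\end{pmatrix}.
\end{equation}
In particular $D_\tau$ is non-singular. It has no zero column, so $|D_\tau^je_m|$ is non-decreasing in $j$ for $m\in I_\tau$. Suppose that this sequence is bounded. Then
$$T^je_m=D_\tau^je_m+\sum_{l<j}(T')^{j-1-l}CD_\tau^le_m$$
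is bounded if $\tau=1$, and is $O(j^{c_{\tau-1}}\lambda_{\tau-1}^j)$ if $\tau>1$. This contradicts (1). Hence $|D_\tau^je_m|\to\infty$, and a further power of $T$ satisfies (3). Taking this power preserves the partition, as well as properties (1) and (2) with new $\lambda_\tau$ and $p_m$.
\end{proof}

\subsection{Separating the top level}

Let $T$ be as in Proposition \ref{prop:levels} and fix a level $\tau$. Write $\z'$ for the variables of level less than $\tau$, and $\z''$ for those of level $\tau$. By a \emph{$T$-Mahler vector of level at most $\tau$}, we mean a vector with coordinates in $k[[\z',\z'']]$ which satisfies an invertible system over $k(\z',\z'')$. Vectors of level at most $0$ are constant. The next result extracts the dependence on the slower variables.

\begin{prop}\label{prop:split}
Let $\f\neq0$ be a $T$-Mahler vector of level at most $\tau$. Then $\f=h\ph$, where $\ph$ is a $T$-Mahler vector of level at most $\tau-1$ and $h$ is a matrix with entries in $k(\z')[[\z'']]$.
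\end{prop}

\begin{proof}
Put $K'=k(\z')$ and $\Omega'=\Frac k[[\z']]$. For a vector $\bm g=\sum_u\bm g_u(\z')\,(\z'')^u$ of power series, let $V_M(\bm g)\subseteq\Omega'$ be the $K'$-span of the coordinates of the $\bm g_u$ with $|u|\leq M$. This space has finite dimension. We use three inclusions.

First, $V_M(A\bm g)\subseteq V_M(\bm g)$ for every matrix $A$ over $k[\z',\z'']$.

Second, $V_M(\bm g)\subseteq V_{M+\deg q}(q\bm g)$ for every non-zero $q\in k[\z',\z'']$. Indeed, let $\psi:\Omega'\to K'$ be a $K'$-linear form which vanishes on the right-hand side, and apply it coefficientwise. Then $q\,\psi(\bm g)=\psi(q\bm g)$ has order greater than $M+\deg q$ in $\z''$. Hence $\psi(\bm g)$ has order greater than $M$, which means that $\psi$ vanishes on $V_M(\bm g)$.

Third, $V_M(\sigma\bm g)\subseteq K'\sigma(V_{M/2}(\bm g))$. Indeed, with the notation of \eqref{eq:block}, $\sigma$ sends $\bm g_u\cdot(\z'')^u$ to $\sigma(\bm g_u)(\z')^{Cu}(\z'')^{D_\tau u}$, and $|D_\tau u|\geq2|u|$.

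Now write the system of $\f$ as $q\f=A\sigma(\f)$, with $q$ and $A$ polynomial. Put $d=\deg q$ and $V_M=V_M(\f)$. The three inclusions give
\begin{equation}\label{eq:VM}
V_M\subseteq K'\sigma(V_{(M+d)/2})\,,
\end{equation}
so $\dim V_M\leq\dim V_{(M+d)/2}$. By induction on the integer $M\geq d$, we get $V_M=V_d$. Choose a basis $\ph$ of $V_d$ among the coordinates of the $\f_u$. Expanding all the $\f_u$ in this basis gives $\f=h\ph$. Finally, \eqref{eq:VM} with $M=d$ gives $\ph=B\sigma(\ph)$ for a square matrix $B$ over $K'$. This matrix is invertible because the coordinates of $\ph$ are linearly independent.
\end{proof}

\section{Two independence results for power series}

The results of this section concern arbitrary power series, and use no functional equation.

\subsection{Series supported on transverse monoids}

Let $\bm Y=(Y_1,\ldots,Y_d)$. For a submonoid $M$ of $\N^d$, we write $k[[M]]$ for the ring of series in $k[[\bm Y]]$ whose exponents lie in $M$. Series in pairwise independent monomials, which correspond to monoids with one generator, are familiar from the study of Mahler functions at several points (compare \cite[Section 3]{AF3}). We need monoids of any rank.

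\begin{prop}\label{prop:web}
Let $k$ be a field, and let $M_1,\ldots,M_s$ be finitely generated submonoids of $\N^d$. Assume that for $a\neq b$, no non-zero element of $M_a$ lies in the $\Q$-span of $M_b$. For each $a$, let $\bm g_a$ be a finite family in $k[[M_a]]$ which is algebraically independent over $k(\bm Y)$. Then the family $(\bm g_1,\ldots,\bm g_s)$ is algebraically independent over $k(\bm Y)$.
\end{prop}

The proof uses a counting argument which is classical in model theory: a finite family cannot depend on each of many independent families. These families are provided by the following lemma.

\begin{lem}\label{lem:copies}
Let $M$ be a finitely generated submonoid of $\N^d$, and let $w:\Z^d\to\Z$ be a linear form which is positive on $M\setminus\{0\}$. Let $k'=k(t_1,\ldots,t_m)$ with indeterminates $t_i$, and let $\theta_i$ be the automorphism of $k'[[\bm Y]]$ given by $\bm Y^u\mapsto t_i^{w(u)}\bm Y^u$. If a finite family $\bm g$ in $k[[M]]$ is algebraically independent over $k(\bm Y)$, then $(\theta_1\bm g,\ldots,\theta_m\bm g)$ is algebraically independent over $k'(\bm Y)$.
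\end{lem}

\begin{proof}
The family $\bm g$ stays algebraically independent over $k(t_i,\bm Y)$, as one sees by taking coefficients in $t_i$. Since $\theta_i$ induces an automorphism of this field, the same holds for $\theta_i\bm g$.

The form $w$ takes each value finitely many times on $M$, so $\theta_i\bm g$ lies in $k[\bm Y][[t_i]]$. A relation between the $\theta_i\bm g$ with coefficients in $k[\bm t,\bm Y]$ is an identity in $k[[\bm t,\bm Y]]$, and it may therefore be read in $k(\bm Y)[[\bm t]]$. In this last ring, the subrings $k(\bm Y)[[t_i]]$ are linearly disjoint over $k(\bm Y)$, because they involve distinct variables. Each family $(t_i,\theta_i\bm g)$ is algebraically independent over $k(\bm Y)$, so their union is too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:web}]
We use induction on $s$, for all fields $k$ at once. The case $s=1$ is trivial. Let $s\geq2$ and suppose that the conclusion fails. By induction, $(\bm g_2,\ldots,\bm g_s)$ is algebraically independent. Hence $\bm g_1$ is algebraically dependent over $k(\bm Y,\bm g_2,\ldots,\bm g_s)$.

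No non-trivial nonnegative rational combination of the non-zero generators of $M_1$ lies in the $\Q$-span of $M_2$. By Gordan's theorem, there is an integral linear form $w$ which vanishes on $M_2$ and is positive on $M_1\setminus\{0\}$. Let $l_1$ and $l_2$ be the sizes of $\bm g_1$ and $\bm g_2$. Take $m=l_2+1$, and define $k'$ and the $\theta_i$ as in Lemma \ref{lem:copies}. Let $B$ be the field generated over $k'(\bm Y)$ by all the $\theta_i\bm g_b$ with $b\geq3$.

Each $\theta_i$ fixes $\bm g_2$. Therefore each family $\theta_i\bm g_1$ is algebraically dependent over $B(\bm g_2)$, and
$$\tr_B(\theta_1\bm g_1,\ldots,\theta_m\bm g_1)\leq l_2+m(l_1-1)<ml_1\,.$$
On the other hand, $(\theta_i\bm g_1)_i$ is a family in $k'[[M_1]]$ which is algebraically independent over $k'(\bm Y)$, by Lemma \ref{lem:copies}. For each $b\geq3$, extract a transcendence basis over $k'(\bm Y)$ from the family $(\theta_i\bm g_b)_i$, which lies in $k'[[M_b]]$. The induction hypothesis over $k'$, applied to $M_1,M_3,\ldots,M_s$, shows that the transcendence degree above equals $ml_1$. This is a contradiction.
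\end{proof}

\subsection{Values of power series in a field of sequences}\label{sec:field}

We introduce a valued field which records the behavior of a sequence of series at a given scale. It is a variant of Robinson's asymptotic field \cite{LR}.

Fix a sequence of positive real numbers $N_\nu\to\infty$ and a non-principal ultrafilter $\U$ on $\N$. For a sequence $x=(x_\nu)$ in $\Omega$, put
$$v(x)=\lim_{\U}\frac{\ord x_\nu}{N_\nu}\in[-\infty,+\infty]\,.$$
The sequences with $v>-\infty$ form a ring, and those with $v=+\infty$ form an ideal of it. The quotient is a field on which $v$ is a real valuation. We let $\HH$ be its completion, and we embed $\Omega$ in $\HH$ by constant sequences.

The \emph{degree} of a rational function is the larger of the total degrees of its numerator and its denominator, in lowest terms. For a sequence $x$ in $K$, put
$$\delta(x)=\lim_{\U}\frac{\deg x_\nu}{N_\nu}\,.$$
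The classes of the sequences with $\delta<\infty$ form a subfield $\K$ of $\HH$. Those with $\delta=0$ form a subfield $\K_0$, and $K\subseteq\K_0\subseteq\K$.

A non-zero rational function $r$ satisfies $|\ord r|\leq\deg r$. Hence a sequence with $\delta<\infty$ is zero in $\HH$ only if it vanishes for $\U$-almost all $\nu$. It follows that $\delta$ is well defined on $\K$, and we have the Liouville inequality
\begin{equation}\label{eq:liouville}
|v(x)|\leq\delta(x)\qquad\text{for all }x\in\K\setminus\{0\}\,.
\end{equation}
In particular, $v$ is trivial on $\K_0$. If $Q$ is a polynomial over $\K_0$ of degree at most $D$ in each variable and $x_1,\ldots,x_l\in\K$, then passing to a common denominator gives
\begin{equation}\label{eq:degree}
\delta(Q(x_1,\ldots,x_l))\leq D\,(\delta(x_1)+\cdots+\delta(x_l))\,.
\end{equation}

A power series over a trivially valued subfield of $\HH$ converges at every point whose coordinates have positive valuation. The main result of this subsection concerns these values. Its proof is a form of the auxiliary polynomial construction of Mahler's method, close to those of Masser \cite{Mas} and of Adamczewski and Faverjon \cite{AF1}.

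\begin{prop}\label{prop:values}
Let $k'$ be a subfield of $\K_0$ and let $d\geq1$. Let $\bm x=(x_1,\ldots,x_d)\in\K^d$ be algebraically independent over $k'$, with $v(x_i)>0$ for all $i$. If a finite family $\bm g$ in $k'[[X_1,\ldots,X_d]]$ is algebraically independent over $k'(\bm X)$, then $\bm g(\bm x)$ is algebraically independent over $\K$.
\end{prop}

\begin{proof}
Suppose not. Then $\bm g(\bm x)$ is algebraically dependent over a finitely generated extension of $k'(\bm x)$ inside $\K$. Let $\bm b=(b_1,\ldots,b_e)$, with $e\geq0$, be a transcendence basis of this extension. There is a non-zero polynomial $P$ over $k'$ such that $P(\bm x,\bm b,\bm g(\bm x))=0$. Put
$$F(\bm X,\bm Z)=P(\bm X,\bm Z,\bm g(\bm X))\in k'[[\bm X]][Z_1,\ldots,Z_e]\,.$$
Then $F(\bm x,\bm b)=0$, and $F\neq0$ by the assumption on $\bm g$. Let $\alpha$ be the order of $F$ in $\bm X$, and let $\beta$ be its total degree in $\bm Z$.

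Let $\mathcal P(M,D)$ be the space of polynomials over $k'$ of total degree less than $M$ in $\bm X$ and at most $D$ in $\bm Z$. Its dimension is $\binom{M+d-1}{d}\binom{D+e}{e}$. Fix an integer $C\geq1$ and let $D$ be large. Multiplication by $F$, followed by truncation at order $CD$ in $\bm X$, is an injective linear map
$$\mathcal P(CD-\alpha,D-\beta)\longrightarrow\mathcal P(CD,D)\,.$$
Its image has codimension $O(D^{d+e-1})$ as $D\to\infty$. The subspace $\mathcal P(D,D)$ has dimension $\gg D^{d+e}$, so for large $D$ it contains a non-zero element $Q$ of this image. Thus $Q=FG+H$, where $G$ is a polynomial and $H\in k'[[\bm X]][\bm Z]$ has order at least $CD$ in $\bm X$ and degree at most $D$ in $\bm Z$. Since $Q(\bm x,\bm b)=H(\bm x,\bm b)$, we obtain
$$v(Q(\bm x,\bm b))\geq CD\min_iv(x_i)-D\sum_j|v(b_j)|\,.$$
The family $(\bm x,\bm b)$ is algebraically independent over $k'$, so $Q(\bm x,\bm b)\neq0$. By \eqref{eq:liouville} and \eqref{eq:degree},
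$$v(Q(\bm x,\bm b))\leq D\Big(\sum_i\delta(x_i)+\sum_j\delta(b_j)\Big)\,.$$
These two inequalities are incompatible when $C$ is large enough.
\end{proof}

\section{Proofs of Theorem \ref{thm:free} and Theorem \ref{thm:main}}

In the first three subsections, $k$ is any field and $T_1,\ldots,T_r$ are pairwise non-resonant. Replacing the matrices by powers changes neither this assumption nor the fields $\MM_{T_i}$. We therefore assume that each $T_i$ satisfies the conclusion of Proposition \ref{prop:levels}.

Let $\mathcal A$ be the set of pairs $a=(i,\tau)$, where $\tau$ is a level of $T_i$. We write $I_a$, $\lambda_a$, $c_a$ and $p_{a,m}$ (for $m\in I_a$) for the corresponding data. Let $\mathcal C$ be the countable subfield of $\R$ generated by the coordinates of all the $p_{a,m}$.

\subsection{Choice of a common scale}

We first choose how many times each level is iterated.

\begin{lem}\label{lem:scale}
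There are real numbers $N_\nu\to\infty$, and for each $a\in\mathcal A$ integers $j_{a,\nu}\to\infty$ and a real number $\kappa_a>0$, such that
$$j_{a,\nu}^{\,c_a}\,\lambda_a^{j_{a,\nu}}/N_\nu\longrightarrow\kappa_a\,,$$
and such that $\kappa_a/\kappa_b\notin\mathcal C$ whenever $c_a\neq c_b$ or $\lambda_a$ and $\lambda_b$ are multiplicatively independent.
\end{lem}

\begin{proof}
Put $\ell_a=\log\lambda_a$, $\bm1=(1)_{a\in\mathcal A}$ and $\bm c=(c_a)_{a\in\mathcal A}$. In the torus $\prod_a\R/\ell_a\Z$, let $H$ be the closure of the image of $\R\bm1+\R\bm c$. It is a subtorus, so it is the image of a linear subspace $\mathfrak h\subseteq\R^{\mathcal A}$ which contains $\bm1$ and $\bm c$.

Every point of $H$ is a limit point of $X\bm1-(\log X)\bm c$ as $X\to+\infty$. Indeed, it is enough to check this for the points $s\bm1+s'\bm c$. Given $\varepsilon>0$, there are arbitrarily large $Y$ such that $-Y\bm c$ is within $\varepsilon$ of $s'\bm c$ in the torus. The set of $X$ such that $X\bm1$ is within $\varepsilon$ of $s\bm1$ has bounded gaps. It therefore contains some $X=e^Y+O_\varepsilon(1)$, and then $\log X=Y+o(1)$.

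Let $(a,b)$ be a pair as in the statement. The form $\xi\mapsto\xi_a-\xi_b$ is non-zero on $\mathfrak h$. If $c_a\neq c_b$, this holds because $\bm c\in\mathfrak h$. If $\ell_a/\ell_b\notin\Q$, it holds because $H$ projects onto $\R/\ell_a\Z\times\R/\ell_b\Z$. By avoiding countably many affine hyperplanes, we find $\xi\in\mathfrak h$ such that the numbers $\kappa_a=e^{-\xi_a}\ell_a^{-c_a}$ satisfy $\kappa_a/\kappa_b\notin\mathcal C$ for all these pairs.

Finally, choose $X_\nu\to\infty$ and integers $j_{a,\nu}$ such that
$$X_\nu-c_a\log X_\nu=\xi_a+j_{a,\nu}\ell_a+o(1)\,.$$
Then $j_{a,\nu}\sim X_\nu/\ell_a$, and $N_\nu=e^{X_\nu}$ has the required property.
\end{proof}

We fix these data, with all $j_{a,\nu}\geq1$, and we form the fields $\K_0\subseteq\K\subseteq\HH$ of Section \ref{sec:field} for the sequence $(N_\nu)$. For $a=(i,\tau)$ and $m\in I_a$, we have
\begin{equation}\label{eq:pi}
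T_i^{j_{a,\nu}}e_m/N_\nu\longrightarrow\pi_{a,m}:=\kappa_ap_{a,m}\,.
\end{equation}
The next lemma is the only place where non-resonance is used.

\begin{lem}\label{lem:transverse}
Let $a\neq b$ in $\mathcal A$. No non-zero element of $\sum_{m\in I_a}\N\pi_{a,m}$ lies in $\sum_{m\in I_b}\Q\pi_{b,m}$.
\end{lem}

\begin{proof}
Let $a=(i,\tau)$ and $b=(i',\tau')$, and suppose that $p\neq0$ belongs to both sets. A non-zero coordinate of $p$ lies in $\kappa_a\mathcal C\cap\kappa_b\mathcal C$, so $\kappa_a/\kappa_b\in\mathcal C$. Hence $c_a=c_b$, and $\lambda_a^e=\lambda_b^{e'}$ for some integers $e,e'\geq1$. Moreover, $p$ is nonnegative, $T_ip=\lambda_ap$ and $T_{i'}p=\lambda_bp$.

If $i\neq i'$, this shows that $T_i$ and $T_{i'}$ are resonant. If $i=i'$, it shows that $(\lambda_a,c_a)=(\lambda_b,c_b)$, so $a=b$. Both cases are excluded.
\end{proof}

\subsection{Independence of the levels}

Let $a=(i,\tau)\in\mathcal A$. As before, $\z'$ and $\z''$ denote the variables of level less than $\tau$ and of level $\tau$ for $T_i$. For $g\in k[[\z',\z'']]$, let $\rho_a(g)\in\HH$ be the class of the sequence $(\sigma_{T_i}^{j_{a,\nu}}(g))_\nu$. If $u$ is an exponent of $g$, then
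$$0\leq\ord\sigma_{T_i}^{j_{a,\nu}}(g)\leq|T_i^{j_{a,\nu}}u|\,.$$
The right-hand side is $O(N_\nu)$, and it is $o(N_\nu)$ if $g\in k[[\z']]$. Hence $\rho_a$ extends to a field embedding of $\Frac k[[\z',\z'']]$ in $\HH$, and $v$ is trivial on the image of $\Omega'=\Frac k[[\z']]$. The same estimates show that
$$\rho_a(k(\z',\z''))\subseteq\K\qquad\text{and}\qquad\rho_a(k(\z'))\subseteq\K_0\,.$$

For $m\in I_a$, the element $x_{a,m}=\rho_a(z_m)$ has valuation $|\pi_{a,m}|>0$. We can therefore define a ring homomorphism $\Omega'[[\z'']]\to\HH$ by
$$\sum_ug_u\cdot(\z'')^u\longmapsto\sum_u\rho_a(g_u)\,\bm x_a^u\,.$$
It agrees with $\rho_a$ on $k[[\z',\z'']]$. Indeed, the two maps agree on polynomials in $\z''$, and both send a series of order at least $M$ in $\z''$ to an element of valuation at least $M\min_mv(x_{a,m})$. We denote this homomorphism by $\rho_a$ as well, and we put
$$R_a=\rho_a\big(k(\z')[[\z'']]\big)\subseteq\HH\,.$$

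\begin{prop}\label{prop:pieces}
The fields $\K(R_a)$, for $a\in\mathcal A$, are algebraically disjoint over $\K$.
\end{prop}

\begin{proof}
We first express all the $x_{a,m}$ in common coordinates. Let $\Gamma\subseteq\R^n$ be the $\Q$-span of all the vectors $\pi_{a,m}$, and let $d=\dim_\Q\Gamma$. In $\operatorname{Hom}_\Q(\Gamma,\R)\simeq\R^d$, the forms which are positive on every $\pi_{a,m}$ make up an open convex cone. This cone contains the form $s$ given by the sum of the coordinates. It therefore contains a basis of $\Q$-valued forms in which $s$ has positive coefficients. Take the dual basis of $\Gamma$ and divide it by a suitable positive integer. We obtain a basis $\eta_1,\ldots,\eta_d$ of $\Gamma$ such that $s(\eta_l)>0$ for all $l$, and such that the coordinate vector $u_{a,m}$ of $\pi_{a,m}$ lies in $\N^d\setminus\{0\}$.

Let $y_l\in\K$ be the class of the sequence of Laurent monomials $\z^{\lfloor N_\nu\eta_l\rfloor}$, where the integer part is taken coordinatewise. Then $v(y_l)=s(\eta_l)>0$, and \eqref{eq:pi} gives
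\begin{equation}\label{eq:xy}
x_{a,m}\in\K_0\cdot\bm y^{u_{a,m}}\,.
\end{equation}

The $y_l$ are algebraically independent over $\K_0$. To see this, consider a finite relation $\sum_ub_u\bm y^u=0$ with $b_u\in\K_0$. After clearing denominators, the $b_u$ are represented by polynomials whose degree is $o(N_\nu)$ along $\U$, and the relation holds in $K$ for $\U$-almost all $\nu$. The exponents of the term of index $u$ are $N_\nu\sum_lu_l\eta_l+o(N_\nu)$. The vectors $\sum_lu_l\eta_l$ are distinct, so the terms have disjoint supports for $\U$-almost all $\nu$. Hence every $b_u$ is zero.

Let $M_a\subseteq\N^d$ be the monoid generated by the $u_{a,m}$ with $m\in I_a$. By Lemma \ref{lem:transverse}, these monoids satisfy the assumption of Proposition \ref{prop:web}. By \eqref{eq:xy}, every element of $R_a$ is the value at $\bm y$ of a series in $\K_0[[M_a]]$.

Now take, for each $a$, a finite family in $R_a$ which is algebraically independent over $\K$. Write it as $\bm g_a(\bm y)$, with $\bm g_a$ in $\K_0[[M_a]]$. Then $\bm g_a$ is algebraically independent over $\K_0(\bm Y)$. By Proposition \ref{prop:web}, so is the union of the $\bm g_a$. By Proposition \ref{prop:values} with $k'=\K_0$, the union of the $\bm g_a(\bm y)$ is algebraically independent over $\K$.
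\end{proof}

\subsection{Algebraic disjointness}

The functional equations now allow us to return to the Mahler functions themselves.

\begin{prop}\label{prop:return}
Let $\f$ be a $T_i$-Mahler vector of level at most $\tau$, viewed in $\HH$. Then
\begin{enumerate}
\item the coordinates of $\f$ lie in $\K(R_{(i,1)},\ldots,R_{(i,\tau)})$;
\item $\tr_\K(\f)=\tr_K(\f)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $\tau$. There is nothing to prove if $\tau=0$ or $\f=0$. Otherwise, put $a=(i,\tau)$ and $\sigma=\sigma_{T_i}$. Iterating the system $\f=A\sigma(\f)$ gives
$$\f=A\,\sigma(A)\cdots\sigma^{j-1}(A)\,\sigma^j(\f)\,.$$
The matrix $A$ only involves variables of level at most $\tau$. Writing it over a common denominator, we see that the entries of this product of matrices have degree
$$O\Big(1+\sum_{l<j}l^{c_a}\lambda_a^l\Big)=O(j^{c_a}\lambda_a^j)\,,$$
because $\lambda_a>1$. Taking $j=j_{a,\nu}$, we obtain $\f=\mathbf A\rho_a(\f)$ for an invertible matrix $\mathbf A$ over $\K$.

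Write $\f=h\ph$ as in Proposition \ref{prop:split}. The same argument gives $\ph=\mathbf B\rho_a(\ph)$ for an invertible matrix $\mathbf B$ over $\K$. Therefore
$$\f=\mathbf A\,\rho_a(h)\,\mathbf B^{-1}\ph\,.$$
The entries of $\rho_a(h)$ lie in $R_a$, so (1) follows from the induction hypothesis for $\ph$.

For (2), put $k'=\rho_a(k(\z'))\subseteq\K_0$ and $L=\rho_a(k(\z',\z''))=k'(\bm x_a)$. The variables of level greater than $\tau$ are algebraically independent over $k[[\z',\z'']]$, and $\rho_a$ is a field embedding. Hence $\bm x_a$ is algebraically independent over $k'$, and
\begin{equation}\label{eq:copy}
\tr_L(\rho_a(\f))=\tr_K(\f)\,,\qquad\tr_L(\rho_a(\ph))=\tr_K(\ph)\,.
\end{equation}
The entries of $\rho_a(h)$ are values at $\bm x_a$ of power series over $k'$. If some of these entries are algebraically independent over $L$, the corresponding series are algebraically independent over $k'(\bm X)$. So Proposition \ref{prop:values} gives
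$$\tr_\K(\rho_a(h))=\tr_L(\rho_a(h))\,.$$
The induction hypothesis and \eqref{eq:copy} give
$$\tr_\K(\rho_a(\ph))=\tr_\K(\ph)=\tr_K(\ph)=\tr_L(\rho_a(\ph))\,.$$
The coordinates of $\rho_a(\ph)=\mathbf B^{-1}\ph$ lie in $\K(R_{(i,1)},\ldots,R_{(i,\tau-1)})$. By Proposition \ref{prop:pieces} and the last two displays,
$$\tr_\K(\rho_a(h),\rho_a(\ph))=\tr_L(\rho_a(h))+\tr_L(\rho_a(\ph))\geq\tr_L(\rho_a(h),\rho_a(\ph))\,.$$
Thus $L(\rho_a(h),\rho_a(\ph))$ and $\K$ are algebraically disjoint over $L$. The first field contains the coordinates of $\rho_a(\f)$. Using \eqref{eq:copy} again, we conclude that
$$\tr_\K(\f)=\tr_\K(\rho_a(\f))=\tr_L(\rho_a(\f))=\tr_K(\f)\,.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
By Lemma \ref{lem:basic}, it is enough to show that $K(\f_1),\ldots,K(\f_r)$ are algebraically disjoint over $K$ when each $\f_i$ is a $T_i$-Mahler vector. Since $K\subseteq\K$, we have
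$$\tr_K(\f_1,\ldots,\f_r)\geq\tr_\K(\f_1,\ldots,\f_r)=\sum_{i=1}^r\tr_\K(\f_i)=\sum_{i=1}^r\tr_K(\f_i)\,.$$
The first equality follows from Proposition \ref{prop:pieces} and Proposition \ref{prop:return}(1), and the second is Proposition \ref{prop:return}(2). The reverse inequality always holds.
\end{proof}

\subsection{Regularity and linear disjointness}

It remains to exclude algebraic functions in characteristic zero.

\begin{prop}[Regularity]\label{prop:regular}
Assume that $k$ has characteristic zero, and let $T$ be in the class $\F$. Then $K$ is algebraically closed in $\MM_T$.
\end{prop}

For $k=\overline\Q$ this is \cite[Proposition 4.3]{Bre}, from which we take the reduction to a finite $\sigma$-stable extension and the use of integral elements. In place of the arithmetic part of that proof, we look at the branch locus, as is classical in one variable (see \cite[Chapter 5]{Nis}).

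\begin{proof}
Let $\f$ be a $T$-Mahler vector, and let $E$ be the algebraic closure of $K$ in $K(\f)$. We must show that $E=K$. The extension $E/K$ is finite, and $\sigma(E)\subseteq E$. By Lemma \ref{lem:basic}(1), the map
\begin{equation}\label{eq:iso}
E\otimes_{K,\sigma}K\longrightarrow E\,,\qquad g\otimes b\longmapsto b\,\sigma(g)\,,
\end{equation}
is injective. By comparing dimensions, it is an isomorphism.

Let $G=\operatorname{Spec}k[z_1^{\pm1},\ldots,z_n^{\pm1}]$, and let $X\to G$ be the normalization of $G$ in $E$. By purity of the branch locus \cite[Expos\'e X, Section 3]{SGA}, the branch locus of this cover is the zero set of a squarefree Laurent polynomial $P$, possibly $P=1$. The endomorphism of $G$ defined by $\sigma$ is finite and \'etale. So the pullback of $X$ under it is normal, and by \eqref{eq:iso} it is isomorphic to $X$ over $G$. Therefore $\sigma(P)$, which is also squarefree, has the same zero set as $P$. It follows that $\sigma(P)$ is the product of $P$ by a scalar and a monomial.

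Consequently, $T$ permutes the finite set of differences of exponents of $P$. These differences lie in the rational subspace of $\R^n$ formed by the periodic vectors of $T$. This subspace meets $\R_{\geq0}^n$ only at $0$, because $|T^ju|\to\infty$ for every non-zero $u\in\R^n_{\geq0}$. By Gordan's theorem, it is orthogonal to a vector $w$ of positive integers. Writing $t^w\z=(t^{w_1}z_1,\ldots,t^{w_n}z_n)$, we get $P(t^w\z)=t^lP(\z)$ for some $l\in\Z$.

Let $\overline K$ be an algebraic closure of $K$. The substitution $\z\mapsto t^w\z$ defines a homomorphism $\OO(G)\to\overline K[t^{\pm1}]$ which sends $P$ to a unit. Hence
$$\mathcal B=\OO(X)\otimes_{\OO(G)}\overline K[t^{\pm1}]$$
is finite and \'etale over $\overline K[t^{\pm1}]$. As the characteristic is zero, $\mathcal B$ is a product of rings of the form $\overline K[t^{\pm1/e}]$.

The ring $k[[\z]][(z_1\cdots z_n)^{-1}]$ is integrally closed in $\Omega$, so it contains $\OO(X)$. The same substitution therefore gives a homomorphism of $\overline K[t^{\pm1}]$-algebras $\mathcal B\to\overline K((t))$. It factors through one factor of $\mathcal B$. This factor has $e=1$, because $t$ has no $e$-th root in $\overline K((t))$ when $e>1$. Thus, for every $g\in\OO(X)$, the series $g(t^w\z)$ is a Laurent polynomial in $t$. Since all the $w_m$ are positive, $g$ is a Laurent polynomial in $\z$. We conclude that $E=K$.
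\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1). By Proposition \ref{prop:regular}, each $\MM_{T_i}$ is a regular extension of $K$. A regular extension of $K$ is linearly disjoint from every extension from which it is algebraically disjoint \cite[Chapter VIII, Theorem 4.12]{Lang}. By Theorem \ref{thm:free}, this applies to $\MM_{T_i}$ and the compositum of $\MM_{T_1},\ldots,\MM_{T_{i-1}}$, for every $i$. This proves (3). Clearly (3) implies (2).

To see that (2) implies (1), let $S$ and $T$ be resonant, with $a$, $b$ and $p$ as in Definition \ref{defi:res}. The vectors $u\in\R^n$ such that $S^{aj}u=T^{bj}u$ for all $j\in\N$ form a rational subspace which contains $p$. Its intersection with $\R_{\geq0}^n$ is a non-zero rational polyhedral cone, so it contains some $u\in\N^n\setminus\{0\}$. The series
$$f=\sum_{j\geq0}\z^{S^{aj}u}=\sum_{j\geq0}\z^{T^{bj}u}$$
satisfies $f=\z^u+\sigma_S^a(f)=\z^u+\sigma_T^b(f)$. Hence it is both an $M_S$-function and an $M_T$-function.

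The degrees $|S^{aj}u|$ grow exponentially, so they leave arbitrarily long gaps. Suppose that $q_1f=q_2$ with polynomials $q_1\neq0$ and $q_2$. Choose $M\geq\deg q_2$ such that $f$ has no monomial with degree in $(M,M+\deg q_1]$, and let $f_M$ be the sum of the terms of $f$ of degree at most $M$. Then $q_1(f-f_M)=q_2-q_1f_M$ has order greater than $M+\deg q_1$ and degree at most $M+\deg q_1$. So $f=f_M$, which is false. Thus $f$ is not rational.
\end{proof}

\section{Primitive matrices and substitutions}

We first prove the two corollaries stated in the introduction. We then apply them to fixed points of substitutions.

\begin{proof}[Proof of Corollary \ref{coro:indep}]
Each $f_i$ is transcendental over $K$ by Proposition \ref{prop:regular}. The result follows from Theorem \ref{thm:free}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:special}]
By Theorem \ref{thm:main}, we only have to identify the resonant pairs. The nonnegative eigenvectors of a power of a primitive matrix are the multiples of its Perron--Frobenius eigenvector, which gives (1). For (2), the equality $S^ap=T^bp$ forces $s_m^a=t_m^b$ whenever the $m$-th coordinate of $p$ is non-zero. Conversely, if $s_m^a=t_m^b$, we may take $p=e_m$.
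\end{proof}

Let $\mathsf w=\mathsf w_0\mathsf w_1\cdots$ be an infinite word on the alphabet $\{1,\ldots,n\}$, with $n\geq2$. We attach to it the generating series of its prefixes,
$$f_{\mathsf w}(\z)=\sum_{l\geq0}z_{\mathsf w_0}z_{\mathsf w_1}\cdots z_{\mathsf w_{l-1}}\in\Q[[\z]]\,.$$
The next result makes no assumption on multiplicative relations between eigenvalues.

\begin{coro}
Consider finitely many words on $\{1,\ldots,n\}$, none of which is ultimately periodic. Assume that each is fixed by a primitive substitution with non-singular incidence matrix, and that their vectors of letter frequencies are pairwise distinct. Then the corresponding series $f_{\mathsf w}$ are algebraically independent over $\Q(\z)$.
\end{coro}

\begin{proof}
Let $\mathsf w$ be one of the words, let $\zeta$ be its substitution, and let $T$ be the incidence matrix, whose column $c$ counts the letters of $\zeta(c)$. Since $T$ is primitive and $n\geq2$, it is in the class $\F$. Let $f_b$ be the part of $f_{\mathsf w}$ which comes from the indices $l$ with $\mathsf w_l=b$. Cutting $\mathsf w$ into the blocks $\zeta(\mathsf w_l)$ gives $f_b=\sum_cA_{bc}\,\sigma_T(f_c)$, where $A_{bc}$ is a sum of monomials, one for each occurrence of $b$ in $\zeta(c)$. We have $A(1,\ldots,1)=T$, so $A$ is invertible. Hence $f_{\mathsf w}=\sum_bf_b$ is an $M_T$-function.

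Suppose that $f_{\mathsf w}$ is rational. Being a power series, it has a denominator with non-zero constant term. Fix a letter $b$. Substitute $st$ for $z_b$ and $t$ for the other variables, differentiate in $s$ at $s=1$, and multiply by $(1-t)/t$. We find that $\sum_{\mathsf w_l=b}t^l$ is rational. Its coefficients are $0$ or $1$, so they are ultimately periodic. As this holds for every $b$, the word $\mathsf w$ is ultimately periodic, which is excluded.

The vector of letter frequencies of $\mathsf w$ is the normalized Perron--Frobenius eigenvector of $T$. The incidence matrices are therefore pairwise non-resonant, and Corollary \ref{coro:indep} applies.
\end{proof}

\end{document}
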